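\documentclass[10pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\X}{\mathscr{X}}
\newcommand{\Y}{\mathscr{Y}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ku}{\mathrm{ku}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
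\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Algebraic groups with finite cohomology in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Finite group schemes, reductive groups and parabolic groups have finitely generated cohomology, whereas the additive group in characteristic $p$ has infinite dimensional cohomology in every positive degree. We determine where the dividing line falls. In positive characteristic, an algebraic group $G$ has degreewise finite dimensional cohomology, for all finite dimensional coefficients, if and only if some cocharacter acts with positive weights on the Lie algebra of its unipotent radical. For smooth affine groups this condition is also equivalent to finite generation.

As a consequence, finiteness of cohomology implies the Grothendieck existence theorem for $\B G$, which is false in characteristic $0$. The classes which show that the condition is necessary are constructed from complex $K$-theory, spherical Witt vectors and Gauss sums.
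\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

If $G$ is a finite group scheme over a field $k$, then by a theorem of Friedlander and Suslin \cite{FS} the algebra $H^*(G,k)$ is finitely generated, and $H^*(G,V)$ is a finite module over it for every finite dimensional representation $V$. The same holds for reductive groups and their parabolic subgroups \cite{CPSvdK}, and in characteristic $0$ it holds for all affine algebraic groups. In characteristic $p$ it can fail, and whether it does depends on more than the size of the unipotent radical:

\begin{ex}\label{ex:intro}
The ring $H^*(\Ga,k)$ contains a polynomial ring on classes $y_1,y_2,\ldots$ of degree $2$, where $y_i$ has weight $p^i$ for the scaling action of $\Gm$. Now let $G=\Ga^2\rtimes\Gm$, with $\Gm$ acting by weights $a$ and $b$. The cohomology of $G$ is the weight zero part of $H^*(\Ga,k)^{\otimes2}$. If $a>0>b$, then the classes $y_i^{-b}\otimes y_i^{a}$ show that $H^{2(a-b)}(G,k)$ is infinite dimensional.

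If instead $a$ and $b$ are both positive, then $H^i(G,k)=0$ for all $i>0$.
\end{ex}

This paper solves the problem of deciding which algebraic groups have finite cohomology. In geometric language, we classify the groups $G$ for which the stack $\B G$ is cohomologically proper. The answer is the one which the example suggests, but the cup products used there do not suffice to prove it.

\subsection{Positively graded groups and the main theorem}

By an \emph{algebraic group} we mean a group scheme of finite type over a field. It need not be affine, smooth or connected.

\begin{defn}\label{def:graded}
Let $G$ be an algebraic group over $k$, and let $L\subset G_{\bar k}$ be the largest smooth connected affine subgroup. We say that $G$ is \emph{positively graded} if there is a cocharacter $\Gm\to L$ all of whose weights on the Lie algebra of the unipotent radical $R_u(L)$ are positive.
\end{defn}

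Finite group schemes, reductive groups and parabolic subgroups are positively graded. For linear groups this is the condition which underlies non-reductive geometric invariant theory \cite{BDHK}.

\begin{thm*}[Theorem \ref{thm:main}]
For an algebraic group $G$ over a field $k$ of characteristic $p>0$, the following are equivalent:
\begin{itemize}
\item $G$ is positively graded;
\item $H^i(G,V)$ is finite dimensional for all $i$ and all finite dimensional representations $V$;
\item $\B G$ is formally proper over $k$, i.e., it universally satisfies the Grothendieck existence theorem.
\end{itemize}
If $G$ is smooth and affine, they hold if and only if the conclusion of the Friedlander--Suslin theorem holds for $G$.
\end{thm*}

For a smooth connected affine group the result is a dichotomy: either $H^i(G,k)=0$ for all $i>0$, or $H^i(G,k)$ is infinite dimensional for infinitely many $i$.

The new assertion is that a positive grading is necessary. It reduces to the case of a solvable group $U\rtimes T$. If this group is not positively graded, then $U$ has a quotient $\Ga^s$ whose weights satisfy a positive linear relation, and one would like to pull back classes like those of Example \ref{ex:intro}. Unfortunately they may all become zero.

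\begin{ex}
Let $p=2$, and let $U$ be the group of unitriangular $3\times3$ matrices, with $\Gm$ acting on the two superdiagonal entries by weights $a>0>b$. These entries define classes in $H^1(U,k)$ whose product is the coboundary of the corner entry. In characteristic $2$ the class $y_i$ is the square of a class of degree $1$, so every class $y_i^{-b}\otimes y_i^a$ vanishes on $U$.
\end{ex}

Our main technical result says that such classes always leave a trace, possibly in a higher degree.

\begin{thm*}[Theorem \ref{thm:infinite}]
Let a torus $T$ act on a smooth connected unipotent group $U$ of exponent $e$ over an algebraically closed field of characteristic $p$. Suppose that $U$ has a $T$-equivariant quotient $\Ga^s$, $s\geq 1$, whose weights satisfy $\sum n_i\chi_i=0$ with positive integers $n_i$, and let $m=\sum n_i$. Then $H^j(U,k)^T$ is infinite dimensional for some even $j$ with $2m\le j\le 2me/p$.
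\end{thm*}

The idea is to multiply in complex $K$-theory. For a finite group, a product of virtual representations can be tested by evaluating its character at one element, and the $p$-adic valuation of this number bounds the degree in which the product becomes visible in cohomology. Spherical Witt vectors let us define a version of $K$-theory for algebraic groups, which is assembled from their rational cohomology and which agrees with the usual theory on finite subgroups. The role of $y_i$ is then played by a class whose character is a Gauss sum.

\subsection{Applications}

In characteristic $0$ the stack $\B\Ga$ has finite coherent cohomology but is not formally proper \cite[Ex.~1.2.5]{HLP}. There is no such example in characteristic $p$ among quotients of proper schemes:

\begin{thm*}[Theorem \ref{thm:quotients}]
Let an algebraic group $G$ act on a non-empty proper scheme $X$ over an algebraically closed field of characteristic $p$. Then $[X/G]$ is cohomologically proper if and only if it is formally proper, if and only if $G$ is positively graded.
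\end{thm*}

For an arbitrary cohomologically proper stack in characteristic $p$, the stabilizer of every closed point is positively graded (Corollary \ref{cor:closed}). There is also a consequence in characteristic $0$:

\begin{thm*}[Theorem \ref{thm:spread}]
A connected affine algebraic group over an algebraically closed field of characteristic $0$ has a model over a finitely generated ring with degreewise finitely generated cohomology if and only if it is positively graded.
\end{thm*}

\subsubsection{Comparison with earlier work}

That a positive grading is \emph{sufficient} is essentially known. The weight argument for Borel subgroups is classical \cite{CPSvdK,Jantzen}. Halpern-Leistner and Preygel \cite[\S4.3]{HLP} used it, together with descent along proper covers, to prove that $\B G$ is formally proper for reductive $G$, and \S\ref{ssec:sufficient} follows their proof. Alper, Hall and Lim \cite{AHL} prove completeness theorems for actions of graded unipotent groups. Kubrak and Prikhodko \cite{KP} use gradings to construct integral models with finite cohomology, and they observe that $\B\Ga$ has no such model. Touz\'e and van der Kallen \cite{TvdK} prove finite generation with coefficients in any finitely generated commutative algebra, for reductive groups.

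In the other direction, the cohomology of vector groups was computed in \cite{CPSvdK}. We know of no earlier general converse.

Using $K$-theory and characters to force the non-vanishing of cohomology is an idea of Atiyah for finite groups \cite{At61}. It appears as a substitute for cup products at the prime $2$ in \cite{Quillen}, and at higher heights in \cite{BGH}. The comparison between $\Ga$ and $\FF_q$ in Lemma \ref{lem:digits} is a variant of the weight estimates of \cite{CPSvdK}.

\subsection{Conventions and further questions}

\subsubsection{Notation}
We write $H^i(G,V)$ for the cohomology of $\B G$ with coefficients in $V$. For affine $G$ this is rational cohomology, computed by the Hochschild complex $V\otimes k[G^\bullet]$. It commutes with extension of the ground field. A finite group is also regarded as a constant group scheme.

If a torus $T$ acts on a group $H$, then $t\in T$ acts on functions and on cohomology by pullback along $h\mapsto t\cdot h$. Thus a function $\varphi$ has weight $\chi$ if $\varphi(t\cdot h)=\chi(t)\varphi(h)$, and the weights of the cotangent space at the identity are the usual weights of $\Lie H$. Teichm\"uller representatives are denoted by $[x]$.

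\subsubsection{Further questions}

\begin{quest}
Is every cohomologically proper stack in characteristic $p$ formally proper?
\end{quest}

\begin{quest}
Which non-smooth positively graded groups have finitely generated cohomology? Example \ref{ex:nonsmooth} shows that not all of them do.
\end{quest}

%----------------------------------------------------------

\section{Background and first properties of positively graded groups}

\subsection{Recollections on properness for stacks}\label{ssec:recall}

All stacks here are noetherian and algebraic. Following \cite{HLP}, a stack $\Y$ is \emph{complete} along a closed subset $Z$ if restriction to the formal completion along $Z$ is an equivalence on almost perfect complexes. A morphism of finite type $\X\to\mathscr S$ is \emph{formally proper} if $\X\times_{\mathscr S}\Y$ is complete along the preimage of $Z$ for every such pair $(\Y,Z)$ over $\mathscr S$. It is \emph{cohomologically proper} if its higher direct images preserve coherence after every noetherian affine base change. This is property (CP) of \cite{HLP}; see also \cite{AHL,HallLi}. Proper representable morphisms are cohomologically proper.

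We will use the following results of \cite{HLP}.
\begin{enumerate}
\item[(P1)] Formally proper morphisms are closed under composition. A proper representable morphism with a relatively ample line bundle is formally proper (Prop.~1.1.6 and Thm.~4.2.1).
\item[(P2)] A morphism is cohomologically proper if and only if the restriction functors in the definition of formal properness are fully faithful. In particular, formally proper morphisms are cohomologically proper (Thm.~2.4.3).
\item[(P3)] If restriction to the formal completion is fully faithful, and every coherent sheaf on the completion lies in its essential image, then it is an equivalence (Prop.~2.3.3). Formal properness may be tested on underived stacks $\Y$ (Cor.~2.3.5).
\item[(P4)] If $\X'\to\X$ is surjective and cohomologically proper, $\X\to\mathscr S$ is of finite type, and $\X'\to\mathscr S$ is formally proper, then $\X\to\mathscr S$ is formally proper (Thm.~4.3.1).
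\end{enumerate}

\subsection{Criteria for a positive grading}

Let $G$ and $L$ be as in Definition \ref{def:graded}. By a \emph{Borel subgroup} of $G$ we mean a Borel subgroup $B=U\rtimes T$ of $L$. By Chevalley's structure theorem, $(G_{\bar k})^0_{\rm red}/L$ is an abelian variety. Hence $G_{\bar k}/B$ is proper.

\begin{lem}\label{lem:borel}
The following are equivalent:
\begin{enumerate}
\item $G$ is positively graded;
\item some cocharacter $\lambda$ of $T$ has only positive weights on $\Lie U$;
\item for some cocharacter $\lambda$ of $T$, the augmentation ideal $I\subset\bar k[U]$ has only positive weights.
\end{enumerate}
\end{lem}

\begin{proof}
Since $R_u(L)\subset U$, (2) implies (1). Conversely, a cocharacter as in Definition \ref{def:graded} lies in a maximal torus $T'$. After perturbing a large multiple of it, we may assume that it also pairs non-trivially with every root of $L/R_u(L)$. The roots on which it is positive determine a Borel subgroup $B'\supset T'$, and (2) holds for $(B',T')$. This pair is conjugate to $(B,T)$.

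As $\bar k[U]$ is a noetherian domain, $\bigcap I^n=0$. So every weight of $I$ occurs in some $I^n/I^{n+1}=\operatorname{Sym}^n(I/I^2)$ with $n\ge1$. This shows that (2) and (3) are equivalent.
\end{proof}

The failure of these conditions can be seen on a commutative quotient:

\begin{lem}\label{lem:quotient}
Suppose that $k$ has characteristic $p$ and that $G$ is not positively graded. Then there is a surjective homomorphism
\[
f=(f_1,\ldots,f_s)\colon U\to\Ga^s,\qquad s\ge1,
\]
in which each $f_i$ is homogeneous of some weight $\chi_i$, and there are positive integers $n_i$ with $\sum n_i\chi_i=0$.
\end{lem}

\begin{proof}
Let $P=\Hom(U,\Ga)$. It is the kernel of the reduced comultiplication $\bar\Delta\colon I\to I\otimes I$. We claim that every weight of $I$ is a non-empty sum of weights of $P$. Let $\varphi\in I$ be non-zero and homogeneous. Because $U$ is unipotent, the image of $\varphi$ under the iterated map $I\to I^{\otimes n}$ vanishes for large $n$. Take the largest $n\geq 1$ for which it does not vanish. By coassociativity, this image is killed by $\bar\Delta$ applied in any one of the $n$ factors, so it lies in $P^{\otimes n}$. The claim follows.

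Condition (2) of Lemma \ref{lem:borel} fails, so $0$ lies in the convex hull of the weights of $I/I^2$. Thus $0$ is a non-empty sum of weights of $I$, and hence of weights of $P$. Among all relations $\sum_{i=1}^sn_i\chi_i=0$ between weights of $P$ with $s\geq1$ and $n_i>0$, choose one with $s$ minimal. Then for $i\ne j$ the weight $\chi_i$ is not a positive rational multiple of $\chi_j$. Choose a non-zero $f_i\in P$ of weight $\chi_i$.

The image of $f$ is a closed $T$-stable subgroup of $\Ga^s$. If it were proper, then a non-zero additive polynomial would vanish on it, and by $T$-stability we could take this polynomial to be homogeneous. By the minimality of $s$, it would involve only one of the variables. The corresponding $f_i$ would have finite image, and so would vanish, since $U$ is smooth and connected. Hence $f$ is surjective.
\end{proof}

\subsection{Positively graded groups are formally proper}\label{ssec:sufficient}

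\begin{prop}\label{prop:sufficient}
If $G$ is a positively graded algebraic group over a field $k$, then $\B G\to\Spec(k)$ is formally proper.
\end{prop}

We first treat solvable groups. The argument is that of \cite[Prop.~4.3.4]{HLP}, which is stated there for Borel subgroups of reductive groups.

\begin{lem}\label{lem:solvable}
Let $S$ be a noetherian ring, and let $B=U\rtimes T$, where $T$ is a split torus over $S$ and $U$ is a smooth affine $S$-group. Suppose that the augmentation ideal $I\subset S[U]$ has only positive weights for some cocharacter $\lambda$ of $T$.
\begin{enumerate}
\item If $R$ is a noetherian $S$-algebra and $M$ is a $B_R$-module which is finite over $R$, then $\bigoplus_iH^i(B_R,M)$ is a finite $R$-module. Moreover $H^i(B_R,R)=0$ for $i>0$.
\item $\B B\to\Spec(S)$ is formally proper.
\end{enumerate}
\end{lem}

\begin{proof}
We have $H^i(B_R,M)=H^i(U_R,M)^T$, which is computed by the normalized Hochschild complex with terms $(M\otimes_S I^{\otimes i})^T$. The module $M$ has finitely many $\lambda$-weights. The ideal $I$ has positive weights, and its graded pieces are finite over $S$. So these terms are finite over $R$ and vanish for large $i$. If $M=R$, they vanish for all $i>0$. This proves (1).

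For (2), let $\Y$ be a stack over $S$ which is complete along $Z$. By (1) and (P2), restriction from $\Y\times_S\B B$ to its completion is fully faithful. Its essential image is therefore closed under extensions, and by (P3) it suffices to show that this image contains every coherent sheaf $F$.

Such an $F$ is a compatible system of coherent sheaves $F_n$ with $B$-action on the infinitesimal neighborhoods of $Z$. By Nakayama's lemma, the set of $T$-weights of $F_n$ is independent of $n$, and it is finite. The positivity of $I$ implies that the sum $(F_n)_{\ge w}$ of the pieces of $\lambda$-weight at least $w$ is $B$-stable, and that $U$ acts trivially on $(F_n)_{\ge w}/(F_n)_{\geq w+1}$. These subsheaves are direct summands once the action is forgotten, so they define a finite filtration of $F$. Each graded piece is a finite sum of sheaves $F_\chi\boxtimes\chi$, where $\chi$ is a character of $T$ and $F_\chi$ is coherent on the completion of $\Y$. Since $\Y$ is complete, these sheaves lie in the essential image.
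\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sufficient}]
Choose a finite extension $k'/k$ over which a Borel subgroup $B=U\rtimes T$ is defined and $T$ is split. By Lemmas \ref{lem:borel} and \ref{lem:solvable} and by (P1), the composite $\B B\to\Spec(k')\to\Spec(k)$ is formally proper. The morphism $\B B\to\B G$ is representable, proper and surjective, so (P4) applies.
\end{proof}

%----------------------------------------------------------

\section{Cohomology with coefficients in a spectrum}\label{sec:spectra}

In this section $k$ is an algebraically closed field of characteristic $p$ which is not algebraic over $\FF_p$, and $W=W(k)$. We construct generalized cohomology theories for affine algebraic groups over $k$, and we show that certain classes on a finite subgroup of $\Ga^m$ extend to $\Ga^m$.

\subsection{Construction and weight decomposition}

We need one result about spherical Witt vectors \cite[Ex.~5.2.7]{Lurie}; see also \cite[\S2.1]{BSY}. There is a functor $R\mapsto\Sph_R$ from perfect $\FF_p$-algebras to connective $p$-complete $E_\infty$-rings, with natural isomorphisms
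\[
\pi_0\Sph_R\simeq W(R),\qquad \FF_p\otimes\Sph_R\simeq R.
\]
Here $\otimes$ is the smash product, and a ring is identified with its Eilenberg--MacLane spectrum.

Call a spectrum $A$ \emph{$p$-finite} if $\bigoplus_j\pi_jA$ is a finite $p$-group. If $A\neq0$ and $j$ is maximal with $\pi_jA\ne0$, then a subgroup of order $p$ in $\pi_jA$ gives a cofiber sequence
\begin{equation}\label{eq:devissage}
\Sigma^j\FF_p\to A\to A''
\end{equation}
in which $\bigoplus_i\pi_iA''$ is smaller. We refer to induction along these sequences as \emph{d\'evissage}.

\begin{defn}
Let $H$ be an affine algebraic group over $k$, and let $P^\bullet(H)$ be the cosimplicial perfect $k$-algebra obtained from $k[H^\bullet]$ by taking the colimit along Frobenius. For a $p$-finite spectrum $A$, define
\[
h^i(H;A)=\pi_{-i}\Tot\bigl(A\otimes\Sph_{P^\bullet(H)}\bigr).
\]
\end{defn}

These are modules over $W=\pi_0\Sph_k$. They are contravariant in $H$, and cofiber sequences in $A$ give long exact sequences. For $A=\FF_p$ we obtain the cohomology of $P^\bullet(H)$, so
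\begin{equation}\label{eq:perf}
h^0(H;\Sigma^j\FF_p)=h^j(H;\FF_p)=\varinjlim\bigl(H^j(H,k)\xrightarrow{F}H^j(H,k)\xrightarrow{F}\cdots\bigr),
\end{equation}
where $F$ is the $p$-linear map which raises cochains to the $p$-th power.

\begin{lem}\label{lem:finite}
For a finite group $\Gamma$ with classifying space $\B\Gamma$, there is an isomorphism $h^i(\Gamma;A)\simeq A^i(\B\Gamma)\otimes_\ZZ W$, natural in $\Gamma$ and $A$.
\end{lem}

\begin{proof}
For a finite set $E$, evaluation at the points of $E$ gives a map $A\otimes\Sph_{k^E}\to(A\otimes\Sph_k)^E$, natural in $E$. It is an equivalence for $A=\FF_p$, and hence in general by d\'evissage. Since $P^n(\Gamma)=k^{\Gamma^n}$, it follows that $h^i(\Gamma;A)=(A\otimes\Sph_k)^i(\B\Gamma)$.

The external product $A^i(\B\Gamma)\otimes_\ZZ W\to(A\otimes\Sph_k)^i(\B\Gamma)$ is an isomorphism for $A=\FF_p$, because $\B\Gamma$ has finitely many cells in each dimension. As $W$ is flat over $\ZZ$, the general case follows by d\'evissage.
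\end{proof}

Now let a torus $T$ act on $H$. We regard $\Lambda=X^*(T)[1/p]$ as a group of homomorphisms $T(k)\to k^\times$. By \eqref{eq:perf}, the vector space $h^j(H;\FF_p)$ is the direct sum of its eigenspaces $h^j(H;\FF_p)_\chi$ for $\chi\in\Lambda$. A class of weight $\chi$ in the $r$-th term of the colimit has weight $\chi/p^r$.

\begin{lem}\label{lem:weights}
For $p$-finite $A$ there is a decomposition $h^i(H;A)=\bigoplus_{\chi\in\Lambda}h^i(H;A)_\chi$, compatible with long exact sequences and equal to the one above when $A=\FF_p$. It has the following properties.
\begin{enumerate}
\item For every $t\in T(k)$, the operator $t-[\chi(t)]$ is nilpotent on $h^i(H;A)_\chi$.
\item If $H'\to H$ is equivariant with respect to a homomorphism of tori $T'\to T$, then pullback maps $h^i(H;A)_\chi$ to $h^i(H';A)_{\chi|_{T'}}$.
\item If $H^j(H,k)^T$ is finite dimensional whenever $\pi_jA\ne0$, then $h^0(H;A)_0$ has finite length over $W$.
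\end{enumerate}
\end{lem}

\begin{proof}
Since $k$ is not algebraic over $\FF_p$, there is a $\theta\in T(k)$ for which the values $\chi(\theta)$, $\chi\in\Lambda$, are distinct. Let a variable $z$ act by $\theta$, and consider the distinct maximal ideals $\mathfrak m_\chi=(p,z-[\chi(\theta)])$ of the noetherian ring $W[z]$. The modules supported on this set of maximal ideals are closed under submodules, quotients and extensions. Each is the direct sum of its $\mathfrak m_\chi$-power torsion submodules, and taking such a summand is exact. By d\'evissage, $h^i(H;A)$ is a module of this kind, and this defines the decomposition.

The summands are stable under the commutative group $T(k)$. By d\'evissage again, $h^i(H;A)_\chi$ has a finite $T(k)$-stable filtration whose graded pieces are subquotients of the spaces $h^{i+j}(H;\FF_p)_\chi$ with $\pi_jA\neq0$. This gives (1), and (2) follows by applying (1) to the image of the chosen element $\theta'\in T'(k)$. It also gives (3): by \eqref{eq:perf}, the space $h^j(H;\FF_p)_0$ is a sequential colimit of Frobenius twists of $H^j(H,k)^T$, so its dimension is at most that of $H^j(H,k)^T$.
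\end{proof}

\subsection{Vector groups and their finite subgroups}

Let $q=p^r$ with $r\ge2$. The torus $\Gm^m$ acts on $\Ga^m$, and its subgroup $(\FF_q^\times)^m$ preserves $\FF_q^m\subset\Ga^m$. This subgroup has order prime to $p$, so $h^i(\FF_q^m;A)$ is the direct sum of its eigenspaces. We write $h^i(\FF_q^m;A)_\chi$ for the summand on which each $t$ acts by $[\chi(t)]$. By Lemma \ref{lem:weights}(1), restriction maps $h^i(\Ga^m;A)_\chi$ into this summand. Let $\one$ denote the character $(t_1,\ldots,t_m)\mapsto t_1\cdots t_m$.

\begin{prop}\label{prop:extend}
Let $a\in\ZZ$, and let $A$ be a $p$-finite spectrum with $\pi_jA=0$ for $j\ge r-1$. Then restriction
\[
h^0(\Ga^m;A)_{p^a\one}\longrightarrow h^0(\FF_q^m;A)_{p^a\one}
\]
is an isomorphism.
\end{prop}

We recall the cohomology of $\Ga$ and of $\FF_q$ from \cite[Thm.~4.1]{CPSvdK}. For odd $p$,
\[
H^*(\Ga,k)=\textstyle\bigwedge(x_0,x_1,\ldots)\otimes k[y_1,y_2,\ldots],
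\]
where $x_i$ has degree $1$, $y_i$ has degree $2$, and both have weight $p^i$. For $p=2$ it is $k[x_0,x_1,\ldots]$. In both cases $F$ raises the indices by one. So $h^*(\Ga;\FF_p)$ is the algebra of the same shape with generators indexed by all $i\in\ZZ$.

On $\FF_q$, the class $x_i$ restricts to the homomorphism $x\mapsto x^{p^i}$, and $y_i$ restricts to its Bockstein, up to sign. These restrictions depend only on $i$ modulo $r$, and $H^*(\FF_q,k)$ is the algebra of the same shape on any $r$ consecutive indices.

\begin{lem}\label{lem:digits}
Restriction $h^j(\Ga;\FF_p)_{p^a}\to H^j(\FF_q,k)_{p^a}$ is an isomorphism for $j<r$.
\end{lem}

\begin{proof}
After shifting all indices, we may assume that $a=r-1$. We use the indices $0,\ldots,r-1$ for $H^*(\FF_q,k)$. A monomial of degree less than $r$ determines a multiset of fewer than $r$ indices $i$, and its weight is $\sum p^i$. A \emph{carry} replaces $p$ copies of an index $i$ by one copy of $i+1$. It makes the multiset smaller, so at most $r-2$ carries can be performed in succession.

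Suppose first that a monomial in $h^j(\Ga;\FF_p)$ has weight $p^{r-1}$. Carry until no index occurs $p$ times. By uniqueness of base $p$ expansions, what remains is the single index $r-1$. Hence all the original indices lie between $0$ and $r-1$.

Suppose next that a monomial in $H^j(\FF_q,k)$ has weight congruent to $p^{r-1}$ modulo $q-1$. It is not the empty monomial, because $q>2$. Carry as before, but with indices read modulo $r$; this preserves the weight modulo $q-1$. The final multiset has weight between $1$ and $q-1$, so it is again the single index $r-1$. A carry from $r-1$ to $0$ would have to be followed by at least $r-1$ further carries, which is impossible. So no such carry occurred, and the original weight was exactly $p^{r-1}$.

Restriction therefore identifies the monomial bases of the two sides.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:extend}]
By Lemma \ref{lem:digits} and the K\"unneth formula, restriction is an isomorphism with coefficients $\Sigma^j\FF_p$ for every $j<r$. In general, \eqref{eq:devissage} gives a map between exact sequences with five terms, whose coefficients are
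\[
\Sigma^{-1}A'',\quad \Sigma^j\FF_p,\quad A,\quad A'',\quad \Sigma^{j+1}\FF_p.
\]
It is an isomorphism on the first and fourth terms by induction, and on the second and fifth because $j+1<r$. We conclude by the five lemma.
\end{proof}

%----------------------------------------------------------

\section{Groups with infinite cohomology}

\subsection{The non-finiteness theorem}

\begin{thm}\label{thm:infinite}
Let $k$ be an algebraically closed field of characteristic $p$, and let a torus $T$ act on a smooth connected unipotent group $U$ of exponent $e$. Let $f=(f_1,\ldots,f_s)\colon U\to\Ga^s$, $s\geq1$, be a surjective homomorphism in which $f_i$ has weight $\chi_i$. Suppose that $\sum n_i\chi_i=0$ for positive integers $n_i$, and let $m=\sum n_i$. Then $H^j(U,k)^T$ is infinite dimensional for some even $j$ with
\[
2m\le j\le 2me/p.
\]
\end{thm}

Before the proof, we record the form in which it will be used.

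\begin{cor}\label{cor:infinite}
Let $G$ be an algebraic group in characteristic $p$ which is not positively graded, and let $B$ be a Borel subgroup. Then $H^j(B,\bar k)$ is infinite dimensional for infinitely many $j$.
\end{cor}

\begin{proof}
We have $H^j(B,\bar k)=H^j(U,\bar k)^T$. Apply Theorem \ref{thm:infinite} to all positive multiples of the relation provided by Lemma \ref{lem:quotient}.
\end{proof}

The theorem is insensitive to enlarging $k$, so from now on $k$ is as in Section \ref{sec:spectra}. Note that $e$ is a power of $p$ with $e\geq p$. Let $\ku$ be connective complex $K$-theory, and put
\[
N=me/p,\qquad A=(\tau_{\ge2m}\tau_{\le2N}\ku)/p^{m+1},\qquad \bar A=(\tau_{\le2N}\ku)/p^{m+1}.
\]
These spectra are $p$-finite, and there is a canonical map $A\to\bar A$. The non-zero homotopy groups of $A$ lie in the even degrees from $2m$ to $2N$.

\subsection{Characters and Gauss sums}

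For a finite group $\Gamma$ with complex representation ring $R(\Gamma)$, there is a natural ring homomorphism $R(\Gamma)\to\ku^0(\B\Gamma)$. By Lemma \ref{lem:finite}, it induces a natural $W$-linear map
\[
\alpha\colon R(\Gamma)\otimes W\longrightarrow h^0(\Gamma;\bar A).
\]
Fix a primitive $e$-th root of unity $\zeta_e$, and let $\zeta_p=\zeta_e^{e/p}$. If the exponent of $\Gamma$ divides $e$, we view an element of $R(\Gamma)\otimes W$, through its character, as a function on $\Gamma$ with values in the discrete valuation ring $W[\zeta_e]=\ZZ[\zeta_e]\otimes W$. We normalize the valuation by $v(p)=1$.

\begin{lem}[Detection]\label{lem:detect}
Let $C$ be a cyclic group of order $e$ with generator $c$. If $\rho\in R(C)\otimes W$ satisfies $\alpha(\rho)=0$, then $v(\rho(c))>m/(p-1)$.
\end{lem}

\begin{proof}
Let $\sigma$ be the character with $\sigma(c)=\zeta_e$, and restrict along the map from the lens space $Y=S^{2N+1}/C$ to $\B C$. By \cite[Cor.~2.7.6]{At67},
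\[
\ku^0(Y)=K^0(Y)=R(C)/\bigl((\sigma-1)^{N+1}\bigr).
\]
The fiber of $\ku\to\tau_{\le2N}\ku$ has homotopy in degrees at least $2N+2$, and $\dim Y=2N+1$. So $\ku^0(Y)\to(\tau_{\le2N}\ku)^0(Y)$ is an isomorphism, and $K^0(Y)/p^{m+1}$ injects into $\bar A^0(Y)$. As $W$ is flat, it follows that $\rho$ lies in the ideal of $R(C)\otimes W$ generated by $(\sigma-1)^{N+1}$ and $p^{m+1}$. The values of these two elements at $c$ have valuations
\[
\frac{(N+1)p}{e(p-1)}\qquad\text{and}\qquad m+1,
\]
and both are greater than $m/(p-1)$.
\end{proof}

\begin{lem}[Construction]\label{lem:gauss}
Let $q=p^r$ with $r\ge2N+2$. There is an element $g\in W[\zeta_p]$ with $v(g)=1/(p-1)$, and for every $a\ge0$ there are elements
\[
\rho_a\in R(\FF_q^m)\otimes W,\qquad \xi_a\in h^0(\Ga^m;A)_{p^a\one},
\]
such that:
\begin{enumerate}
\item $\rho_a(z_1,\ldots,z_m)=g^m\,[z_1\cdots z_m]^{p^a}$;
\item the image of $\xi_a$ in $h^0(\FF_q^m;\bar A)$ is $\alpha(\rho_a)$.
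\end{enumerate}
\end{lem}

\begin{proof}
For $t\in\FF_q$ let $\psi_t(z)=\zeta_p^{\Tr(tz)}$, where $\Tr\colon\FF_q\to\FF_p$ is the trace. Put
\[
\gamma_a=\sum_{t\in\FF_q^\times}[t]^{-p^a}(\psi_t-1)\ \in R(\FF_q)\otimes W,\qquad g=\gamma_0(1).
\]
Reindexing the sum shows that $\gamma_a$ is an eigenvector of weight $p^a$ for $\FF_q^\times$. Since $\Tr(t^p)=\Tr(t)$, we also have $\gamma_a(1)=g$. Hence $\gamma_a(z)=g\,[z]^{p^a}$ for all $z\in\FF_q$. Modulo the uniformizer $\zeta_p-1$ of $W[\zeta_p]$,
\[
\frac{g}{\zeta_p-1}\equiv\sum_{t\in\FF_q^\times}t^{-1}\Tr(t)=\sum_{i=0}^{r-1}\sum_{t\in\FF_q^\times}t^{p^i-1}=-1.
\]
So $v(g)=1/(p-1)$; this is the first case of Stickelberger's congruence. Let $\rho_a$ be the external product of $m$ copies of $\gamma_a$. It satisfies (1), and it has weight $p^a\one$.

The element $\rho_a$ is a $W$-linear combination of products of $m$ virtual representations of rank zero. The class of such a representation lifts to $\tau_{\ge2}\ku$, so a product of $m$ of them lifts to $\tau_{\ge2m}\ku$. Thus $\alpha(\rho_a)$ is the image of a class $\eta_a\in h^0(\FF_q^m;A)$. After projecting to the eigenspace, we may assume that $\eta_a$ has weight $p^a\one$. Since $2N<r-1$, Proposition \ref{prop:extend} extends $\eta_a$ to the required class $\xi_a$.
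\end{proof}

\subsection{Proof of Theorem \ref{thm:infinite}}

Suppose that $H^j(U,k)^T$ is finite dimensional for every even $j$ with $2m\le j\le2N$. By Lemma \ref{lem:weights}(3), the $W$-module $M=h^0(U;A)_0$ has finite length $\ell$. Choose $q=p^r$ with
\[
r\ge2N+2,\qquad q>n_1p^{\ell},
\]
and let $g$, $\rho_a$ and $\xi_a$ be as in Lemma \ref{lem:gauss}.

\medskip
\noindent\emph{Step 1: A linear relation on $U$.}

Let $\phi\colon U\to\Ga^m$ be the homomorphism whose components are the $f_i$, with $f_i$ repeated $n_i$ times. It is equivariant with respect to a homomorphism $T\to\Gm^m$, under which $\one$ pulls back to $\sum n_i\chi_i=0$. By Lemma \ref{lem:weights}(2), the classes $\phi^*\xi_0,\ldots,\phi^*\xi_\ell$ lie in $M$.

These classes define a map $W^{\ell+1}\to M$. Its kernel is not contained in $pW^{\ell+1}$, since its image has length at most $\ell$. So there are $b_0,\ldots,b_\ell\in W$, not all divisible by $p$, with
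\begin{equation}\label{eq:relation}
\phi^*\Bigl(\sum_{a=0}^\ell b_a\xi_a\Bigr)=0.
\end{equation}

\medskip
\noindent\emph{Step 2: Restriction to cyclic groups.}

Let $z\in\FF_q$. Because $f$ is surjective, there is a $u\in U(k)$ with $f(u)=(z,1,\ldots,1)$. Let $C\to U$ be the homomorphism from the cyclic group of order $e$ which sends the generator $c$ to $u$. Its composite with $\phi$ factors through a homomorphism $\iota\colon C\to\FF_q^m$.

Put $\rho=\iota^*\sum_ab_a\rho_a$. By Lemma \ref{lem:gauss}(2) and naturality, $\alpha(\rho)$ is the image in $h^0(C;\bar A)$ of the left side of \eqref{eq:relation}. So $\alpha(\rho)=0$, and Lemma \ref{lem:detect} gives $v(\rho(c))>m/(p-1)$.

\medskip
\noindent\emph{Step 3: Counting roots.}

By Lemma \ref{lem:gauss}(1),
\[
\rho(c)=g^m\sum_{a=0}^\ell b_a[z]^{n_1p^a},\qquad v(g^m)=\frac{m}{p-1}.
\]
Hence the sum is not a unit. Reducing modulo $p$, we find that
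\[
\sum_{a=0}^\ell\bar b_a\,z^{n_1p^a}=0\qquad\text{for all }z\in\FF_q.
\]
The left side is a non-zero polynomial of degree less than $q$. This contradiction proves the theorem. \qed

%----------------------------------------------------------

\section{Applications}

\subsection{Classification of groups with finite cohomology}

\begin{thm}\label{thm:main}
Let $G$ be an algebraic group over a field $k$ of characteristic $p>0$. The following are equivalent:
\begin{enumerate}
\item $G$ is positively graded;
\item $\B G$ is formally proper over $k$;
\item $\B G$ is cohomologically proper over $k$;
\item $H^i(G,V)$ is finite dimensional for all $i$ and all finite dimensional representations $V$.
\end{enumerate}
If $G$ is smooth and affine, then they are equivalent to:
\begin{enumerate}\setcounter{enumi}{4}
\item $H^*(G,k)$ is a finitely generated algebra, and $H^*(G,V)$ is a finite module over it for every finite dimensional representation $V$.
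\end{enumerate}
If $G$ is smooth, affine and connected, then they are also equivalent to each of:
\begin{enumerate}\setcounter{enumi}{5}
\item $H^i(G,k)=0$ for all $i>0$;
\item $H^*(G,k)$ is a finitely generated algebra;
\item $H^i(G,k)$ is finite dimensional for all but finitely many $i$.
\end{enumerate}
\end{thm}

\begin{proof}
The implication $(1)\Rightarrow(2)$ is Proposition \ref{prop:sufficient}, $(2)\Rightarrow(3)$ is (P2), and $(3)\Rightarrow(4)$ is immediate.

Assume (4). Let $B$ be a Borel subgroup, defined over a finite extension $k'$ of $k$. The morphism $\pi\colon\B B\to\B G$ is representable and proper, so the sheaves $R^j\pi_*\mathcal O$ are finite dimensional representations of $G$. By the Leray spectral sequence, every $H^i(B,k')$ is finite dimensional. Corollary \ref{cor:infinite} now gives (1).

The remaining conditions are handled after extending scalars to $\bar k$; note that finite generation descends to $k$. Let $G$ be smooth and affine. Then $G^0/B$ is the flag variety of a reductive group, so $H^*(G^0/B,\mathcal O)=k$ by Kempf's vanishing theorem \cite[II.4.5]{Jantzen}. Therefore
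\begin{equation}\label{eq:kempf}
H^*(G^0,V)=H^*(B,V)
\end{equation}
for every representation $V$.

Assume (1). By \eqref{eq:kempf} and Lemma \ref{lem:solvable}(1), we have $H^*(G^0,k)=k$, and $H^*(G^0,V)$ has finite total dimension whenever $V$ is finite dimensional. Let $\Gamma=G/G^0$. Then $H^*(G,k)=H^*(\Gamma,k)$. By the theorem of Evens \cite{Evens}, this algebra is finitely generated, and $H^*(\Gamma,H^*(G^0,V))$ is a finite module over it. The Hochschild--Serre spectral sequence gives (5). Conversely (5) implies (4), because $H^0(G,k)=k$.

If $G$ is moreover connected, we have just shown $(1)\Rightarrow(6)$. The implications $(6)\Rightarrow(7)\Rightarrow(8)$ are clear, and $(8)\Rightarrow(1)$ follows from \eqref{eq:kempf} and Corollary \ref{cor:infinite}.
\end{proof}

\begin{ex}\label{ex:nonsmooth}
Smoothness is needed for (5). Let $G=(\Ga\times\alpha_p)\rtimes\Gm$, with weights $1$ and $-1$. This group is positively graded, so its cohomology is finite dimensional in each degree. There is a non-nilpotent class $y\in H^2(\alpha_p,k)$ of weight $-p$, and the classes $x_i\otimes y^{p^{i-1}}$, $i\geq1$, lie in
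\[
H^*(G,k)=\bigl(H^*(\Ga,k)\otimes H^*(\alpha_p,k)\bigr)^{\Gm}.
\]
A finitely generated subalgebra involves only finitely many of the generators of $H^*(\Ga,k)$. So $H^*(G,k)$ is not finitely generated.
\end{ex}

\subsection{Cohomologically proper stacks}

In this subsection $k$ is an algebraically closed field of characteristic $p>0$.

\begin{cor}\label{cor:closed}
Let $\X$ be a cohomologically proper stack over $k$, and let $x\in\X(k)$ be a closed point. Then the stabilizer $G_x$ is positively graded.
\end{cor}

\begin{proof}
The residual gerbe $\B G_x\to\X$ is a closed immersion, so $G_x$ satisfies condition (4) of Theorem \ref{thm:main}.
\end{proof}

\begin{thm}\label{thm:quotients}
Let an algebraic group $G$ act on a non-empty proper $k$-scheme $X$. The following are equivalent:
\begin{enumerate}
\item $G$ is positively graded;
\item $[X/G]$ is formally proper over $k$;
\item $[X/G]$ is cohomologically proper over $k$.
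\end{enumerate}
\end{thm}

\begin{proof}
Let $B$ be a Borel subgroup. The morphism $[X/B]\to[X/G]$ is representable, proper and surjective.

Assume (1). Apply Sumihiro's equivariant Chow lemma and linearization theorem \cite{Sumihiro} to the irreducible components of $X_{\rm red}$. This gives a $B$-equivariant surjection $X'\to X$, where $X'$ is projective and has a $B$-linearized ample line bundle. By (P1) and Lemma \ref{lem:solvable}, the stack $[X'/B]$ is formally proper over $k$. So is $[X/G]$, by (P4). Thus $(1)\Rightarrow(2)$, and $(2)\Rightarrow(3)$ is (P2).

Assume (3). By Borel's fixed point theorem, $B$ fixes a point of $X(k)$. This point defines a proper representable morphism $\B B\to[X/G]$, so every $H^i(B,k)$ is finite dimensional. Corollary \ref{cor:infinite} gives (1).
\end{proof}

\begin{rem}
By \cite[Thm.~5.1.1]{HLP}, the stack of maps from a formally proper $k$-stack to a stack locally of finite type with quasi-affine diagonal is algebraic. So in characteristic $p$, finiteness of cohomology is enough for the algebraicity of mapping stacks with source $[X/G]$.
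\end{rem}

\subsection{Integral models in characteristic zero}

Let $G$ be a connected affine algebraic group over an algebraically closed field $K$ of characteristic $0$. A \emph{model} of $G$ is a smooth affine group scheme $\cG$ over a finitely generated subring $S\subset K$, with $\cG_K\simeq G$.

\begin{thm}\label{thm:spread}
The following are equivalent:
\begin{enumerate}
\item $G$ is positively graded;
\item $G$ has a model for which $\B\cG\to\Spec(S)$ is formally proper;
\item $G$ has a model for which every $H^i(\cG,S)$ is a finite $S$-module.
\end{enumerate}
\end{thm}

\begin{proof}
Let $B=U\rtimes T$ be a Borel subgroup, and let $\cG$ be any model. After enlarging $S$, we may assume that $S$ is regular, that $\cG$ has connected geometric fibers, and that $B$ extends to a closed subgroup $\mathcal B=\mathcal U\rtimes\mathcal T$ with $\cG/\mathcal B$ projective. Here $\mathcal T$ is a split torus, and $\mathcal U$ is smooth with connected unipotent fibers. In each geometric fiber $\mathcal B$ is then a Borel subgroup, and the weights on $\Lie\mathcal U$ are those of $\Lie U$. By generic flatness the enlarged ring can be taken flat over the original one, so condition (3) is preserved.

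If (1) holds, then Lemma \ref{lem:solvable} applies to $\mathcal B$, because $S[\mathcal U]\subset K[U]$. Now (P4) gives (2), and (2) implies (3) by (P2).

Assume (3), and let $\kappa$ be the residue field of a closed point of $S$. It is a finite field. The Hochschild complex of $\cG$ consists of flat modules, and $\kappa$ has a finite resolution by finite projective $S$-modules. So every $H^i(\cG_\kappa,\kappa)$ is finite dimensional. By Theorem \ref{thm:main}, the group $\cG_\kappa$ is positively graded. By Lemma \ref{lem:borel}(2), so is $G$.
\end{proof}

\end{document}
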